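\documentclass{amsart}

\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\x}{\mathbf x}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bbA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\mfl}{\mathfrak l}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\mfn}{\mathfrak n}
\newcommand{\mfu}{\mathfrak u}
\newcommand{\mfw}{\mathfrak w}
\newcommand{\RG}{R\Gamma_c}
\newcommand{\der}{\mathrm{der}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
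\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{displaytheorem}{Theorem}
\renewcommand{\thedisplaytheorem}{\Alph{displaytheorem}}
\newtheorem*{displayproblem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Jordan decomposition in positive depth]{Jordan decomposition for Deligne--Lusztig varieties of positive depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Bonnaf\'e--Rouquier theorem from finite reductive groups to the Moy--Prasad quotients of parahoric subgroups. Given an unramified twisted Levi subgroup and a regular character of its last congruence subgroup, we prove that the corresponding part of the integral $\ell$-adic cohomology of the Deligne--Lusztig variety lies in one degree and does not depend on the parabolic subgroup. It defines a Morita equivalence exactly when the Levi subgroup contains the stabilizer of the character. There is no condition on the residue field or on $\ell \neq p$. Under the standard hypotheses on $p$, this yields a Jordan decomposition of the blocks of a reductive group over $\cO/\varpi^{r+1}$. We prove that this decomposition commutes with Deligne--Lusztig induction in each cohomological degree, for every Borel subgroup.
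\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lusztig's Jordan decomposition \cite{Lus84} organizes the character theory of finite reductive groups. Its first step says that Lusztig induction from a Levi subgroup matches two series of irreducible characters whenever the dual Levi subgroup contains the centralizer of the semisimple parameter. Brou\'e conjectured that this bijection comes from a Morita equivalence, given by a single integral cohomology group of a Deligne--Lusztig variety \cite{Bro90}. Bonnaf\'e and Rouquier proved the conjecture \cite{BR03}, and Bonnaf\'e, Dat and Rouquier showed that the equivalence does not depend on the parabolic subgroup used to define it \cite{BDR17}. These theorems are now the usual first reduction in the modular representation theory of such groups.

Deligne--Lusztig varieties also exist for reductive groups over the finite quotients of the ring of integers $\cO$ of a local field, and more generally for the Moy--Prasad quotients of parahoric subgroups \cite{Lus04,Sta09,CI21}. Much is known about the alternating sums of their cohomology groups, and much less about the individual groups and their integral structure. In this paper we prove the Bonnaf\'e--Rouquier theorem and the independence of the parabolic subgroup in this setting. The role of the semisimple parameter is played by a character of the last congruence subgroup.

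We state the problem and its solution in Section \ref{subsec:intro morita}. Section \ref{subsec:intro jordan} gives the resulting Jordan decomposition of blocks, and Section \ref{subsec:intro DL} gives its compatibility with arbitrary Deligne--Lusztig varieties.

\subsection{Brou\'e's problem in positive depth}\label{subsec:intro morita}

Let $\bG$ be a connected reductive group over a non-archimedean local field with residue field $\FF_q$ of characteristic $p$, and assume that $\bG$ splits over an unramified extension. Let $\bL \subset \bG$ be an unramified twisted Levi subgroup, let $\x$ be a point in its building, and let $r>0$. The quotients of the parahoric subgroups at $\x$ by their subgroups of depth $r+$ define connected algebraic groups $L \subset G$ with a Frobenius map $F$. They have reductive quotients $\bar L \subset \bar G$, and their subgroups of depth $r$ are vector groups $\mfl_r \subset \mfg_r$. For a parabolic subgroup $P=LU$, which need not be $F$-stable, put
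\[
  Y_P=\{g \in G : g^{-1}F(g) \in U\}, \qquad d_P=\dim U+\dim (U \cap FU).
\]
Let $\Lambda$ be the ring of integers of a sufficiently large finite extension of $\QQ_\ell$, where $\ell \neq p$. Then $\RG(Y_P,\Lambda)$ is a complex of $(G^F,L^F)$-bimodules.

A rational linear form $X \in \mfl_r^{*F}$ defines a character of $\mfl_r^F$. The orbits of $X$ give central idempotents $e_X^L \in \Lambda L^F$ and $e_X^G \in \Lambda G^F$. We call $X$ \emph{regular} if the form $X([\cdot,\cdot])$ is nondegenerate in the directions transverse to $\bL$ (Definition \ref{def:regular}). When $\x$ is hyperspecial and $r$ is an integer, this says that the centralizer of $X$ in $\Lie \bar G$ lies in $\Lie \bar L$. We do not ask that $X$ be semisimple or fixed by $\bar L$.

\begin{displayproblem}
Let $X$ be regular. Is $\RG(Y_P,\Lambda)e_X^L$ concentrated in one degree? Is it independent of $P$? When does it define a Morita equivalence?
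\end{displayproblem}

When $\bL$ is a torus, the scalar product formula of \cite{Lus04,Sta09,CI21} answers the last two questions at the level of virtual characters. These characters have been identified with induced Heisenberg--Weil representations, under various hypotheses, in \cite{CS17,CS23,CO21,Nie24}. Bezrukavnikov and Chan proved an equivalence between categories of conjugation-equivariant sheaves on $L$ and $G$ for generic $X$ fixed by $\bar L$, and recorded the first question as open already for tori and $\overline\QQ_\ell$-coefficients \cite[Sections 5 and 10]{BC24}. The closest results on individual cohomology groups that we know of are those of Ivanov and Nie \cite{IN25}. They concern $\overline\QQ_\ell$-coefficients, elliptic tori and Borel subgroups in special position.

\begin{displaytheorem}[\ref{thm:morita}]\label{thm:A}
Let $X \in \mfl_r^{*F}$ be regular.
\begin{enumerate}[label=(\alph*)]
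\item $H_c^i(Y_P,\Lambda)e_X^L=0$ for $i \neq d_P$.
\item The bimodule $\cM_X=H_c^{d_P}(Y_P,\Lambda)e_X^L$ is projective on each side and is independent of $P$.
\item $\cM_X$ induces a Morita equivalence between $\Lambda L^Fe_X^L$ and $\Lambda G^Fe_X^G$ if and only if the stabilizer of $X$ in $\bar G^F$ is contained in $\bar L^F$.
\end{enumerate}
\end{displaytheorem}

The proof in \cite{BR03} rests on the local monodromy along the boundary of a compactification, which has no evident analogue here because $G/P$ is not proper. We instead remove the layers of depths $s$ and $r-s$ from $G$ together, for $s$ increasing from $0$ to $r/2$. Each step changes the complex by an induction and a shift (Proposition \ref{prop:layer}). At the end we are left with a Heisenberg group, where a Mackey formula and Artin's vanishing theorem locate the cohomology. This also gives an explicit formula for $\cM_X$. Reductions to the middle layer appear for characters in \cite{CS17,CS23,Nie24}, and our use of Artin--Schreier sheaves follows Boyarchenko and Weinstein \cite{BW16}.

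\subsection{Jordan decomposition of blocks}\label{subsec:intro jordan}

Now let $\bG$ be a reductive group scheme over $\cO$, let $r \geq 1$ be an integer, and write $\cO_r=\cO/\varpi^{r+1}$. We impose the standard hypotheses on $p$ recalled in Section \ref{subsec:jordan}. They hold for general linear and unitary groups in every residue characteristic. Each semisimple $X_0 \in \mfg_r^{*F}$ defines a central idempotent $b_{X_0}^G$ of $\Lambda \bG(\cO_r)$, which collects the characters of $\mfg_r^F$ whose semisimple part is conjugate to $X_0$.

\begin{displaytheorem}[\ref{thm:jordan}]\label{thm:B}
Let $\bL$ be a lift to $\cO$ of the centralizer of $X_0$. A twist by a linear character followed by Lusztig induction gives an equivalence
\[
  \cJ \colon \Lambda \bL(\cO_r)b_0^L\text{-}\mathrm{mod} \xrightarrow{\ \sim\ } \Lambda \bG(\cO_r)b_{X_0}^G\text{-}\mathrm{mod}.
\]
\end{displaytheorem}

For complex characters of $\GL_n(\cO_r)$, a Jordan decomposition was constructed algebraically by Hill \cite{Hil93}. For odd $p$, an abstract equivalence of this shape can be extracted from Clifford theory and the Weil representation, as in \cite{Ger77,Yu01}. The point of Theorem \ref{thm:B} is that the equivalence is Lusztig induction, and this is what allows us to prove the next result.

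\subsection{Compatibility with Deligne--Lusztig induction}\label{subsec:intro DL}

\begin{displaytheorem}[\ref{thm:compatibility}, \ref{cor:torus}]\label{thm:C}
Let $\bT \subset \bG$ be a maximal torus over $\cO$, let $B \supset T$ be any Borel subgroup, and let $\theta$ be any character of $\bT(\cO_r)$. Let $X_0$ be the semisimple element given by $\theta$ on the last congruence subgroup, and let $\bL \supset \bT$ be as in Theorem \ref{thm:B}. Write $\theta=\phi\theta_0$, where $\phi$ is the linear character used to define $\cJ$. Then for every $i$,
\[
  H_c^{d_B+i}(Y_B,\overline\QQ_\ell)_\theta \cong \cJ\bigl(H_c^{d_{B \cap L}+i}(Y^L_{B \cap L},\overline\QQ_\ell)_{\theta_0}\bigr).
\]
\end{displaytheorem}

Here $Y^L$ denotes the variety formed in $L$. We prove this as an isomorphism of integral complexes, for all parahoric subgroups and with any twisted Levi subgroup in place of $\bT$. If $B$ lies in a parabolic subgroup with Levi factor $L$, it follows from Theorem \ref{thm:A} by transitivity. For a general $B$ we must move the Borel subgroup, and we show that crossing walls on which $X$ is regular changes the complex only by a shift (Theorem \ref{thm:change}). As in \cite{BDR17}, the comparison passes through a variety attached to a pair of parabolic subgroups. The vanishing needed in positive depth uses the commutator argument of Lusztig \cite{Lus04}, in a form close to the one applied to sequences of Borel subgroups in \cite[Section 8]{BC24}.

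Theorem \ref{thm:C} reduces the cohomology of the varieties $Y_B$ to the case of characters that are trivial on the last congruence subgroup. We do not compute the cohomology in that case. We also do not treat the splendid equivalences of \cite{BDR17}.

\section{Notation}

Let $K$ be a non-archimedean local field with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\FF_q$. Let $\breve K$ be the completed maximal unramified extension of $K$, with residue field $k$. All varieties and algebraic groups over $k$ are replaced by their perfections, which does not affect \'etale cohomology \cite[Appendix A]{Zhu17}. In particular, Frobenius maps are invertible. We omit Tate twists.

Let $\bG$ be a connected reductive $K$-group that splits over $\breve K$. A \emph{twisted Levi subgroup} will mean a $K$-subgroup $\bL$ such that $\bL_{\breve K}$ is a Levi factor of a parabolic subgroup of $\bG_{\breve K}$. Fix such an $\bL$, a point $\x$ in the building of $\bL$ over $K$, and a real number $r>0$. The quotient
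\[
  G=\bG(\breve K)_{\x,0}/\bG(\breve K)_{\x,r+}
\]
is a connected affine algebraic group over $k$ with Frobenius map $F$; see \cite[Section 2]{CI21}. Let $G_s$ and $G_{s+}$ be the images of the Moy--Prasad subgroups, and put $\bar G=G/G_{0+}$. For a subgroup $A \subset G$, write $A_s=A \cap G_s$, and write $\bar A$ for its image in $\bar G$.

The group $\bL$ defines a connected subgroup $L \subset G$. By a \emph{parabolic subgroup} $P=LU$ we mean the subgroup defined by a parabolic subgroup of $\bG_{\breve K}$ with Levi factor $\bL_{\breve K}$, and $LU^-$ is its opposite. Let $\mfg_s=\Lie(\bG)(\breve K)_{\x,s}/\Lie(\bG)(\breve K)_{\x,s+}$, and define $\mfl_s$, $\mfu_s$ and $\mfu_s^-$ in the same way. We use the following standard facts \cite{MP94,MP96}.
\begin{enumerate}[label=\textbullet]
\item We have $[G_s,G_t] \subset G_{s+t}$, and $G_s/G_{s+} \cong \mfg_s$ for $0<s \leq r$, compatibly with $F$. For $s,t>0$ the commutator induces the bracket $\mfg_s \times \mfg_t \to \mfg_{s+t}$. Conjugation induces the adjoint action of $\bar G$ on $\mfg_s$, whose differential is the bracket with $\mfg_0$.
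\item An intersection of groups of the form $U$ is the product of its root subgroups in any order, compatibly with the filtration. For $s>0$ we have $G_s=U_s^-L_sU_s$.
\end{enumerate}
We identify $G_r$ with $\mfg_r$ and $L_r$ with $\mfl_r$.

Let $\Psi$ be the set of nonzero weights of the maximal central torus of $\bL$ on $\Lie \bG$. Then
\[
  \mfg_s=\mfl_s \oplus \mfn_s, \qquad \mfn_s=\mfu_s \oplus \mfu_s^-=\bigoplus_{\beta \in \Psi}\mfg_{\beta,s}, \qquad F(\mfg_{\beta,s})=\mfg_{F\beta,s}.
\]
Each $P$ is defined by a cocharacter $\lambda$ of this torus, whose weights are positive on $U$, zero on $L$ and negative on $U^-$. We regard $\mfl_r^*$ as a subspace of $\mfg_r^*$ by extending linear forms by zero on $\mfn_r$.

Let $\Lambda$ be the ring of integers of a finite extension of $\QQ_\ell$, $\ell \neq p$, that contains the roots of unity of order $p|G^F|$. Fix a nontrivial character $\psi \colon \FF_q \to \Lambda^\times$. If $V$ is a $k$-vector space with an $\FF_q$-structure and $X \in V^{*F}$, put
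\[
  e_X=|V^F|^{-1}\sum_{v \in V^F}\psi(-X(v))\,v \in \Lambda V^F.
\]
Cohomology has coefficients in $\Lambda$ unless we say otherwise. Automorphisms of a variety act on cohomology by direct image.

\subsection{Brief glossary}\mbox{}

\smallskip
\noindent
\begin{tabular}{l l}
$X$ & an element of $\mfl_r^{*F}$ \\
$S$ & the stabilizer of $X$ in $L^F$ \\
$e_X^L \in \Lambda\mfl_r^F$ & the sum of the $e_{X'}$ over the $\bar L^F$-orbit of $X$ \\
$e_X^G \in \Lambda\mfg_r^F$ & the sum of the $e_{\xi}$ over the $\bar G^F$-orbit of $X$ \\
$H$, $\chi$ & the group $L_rU$ and the homomorphism $zu \mapsto X(z)$ \\
$Y_P$, $d_P$ & the Deligne--Lusztig variety and the integer $\dim U+\dim(U \cap FU)$
\end{tabular}

\section{Definitions}

\subsection{Cohomology twisted by a function}

For a morphism $f \colon Z \to \bbA^1$, let $\RG(Z,f)$ be the direct summand of
\[
  \RG(\{(z,t) \in Z \times \bbA^1 : t^q-t=f(z)\})
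\]
on which translation of $t$ by $c \in \FF_q$ acts as $\psi(-c)$. This is the cohomology of $Z$ with coefficients in an Artin--Schreier sheaf. It does not change if $f$ is replaced by $f+h^q-h$.

\begin{lemma}\label{lem:tools}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item If $\pi \colon Z' \to Z$ is a torsor under a connected unipotent group of dimension $m$, then $\RG(Z',f\pi) \cong \RG(Z,f)[-2m]$.
\item Let a connected group $D$ act on $Z$, and let $a \mapsto \bar a$ be a surjective homomorphism with connected kernel from $D$ to a vector space. Suppose that
\[
  f(za)=f(z)+\eta_1(\bar a)^q-\eta_2(\bar a)
\]
for linear forms $\eta_1 \neq \eta_2$. Then $\RG(Z,f)=0$.
\item Let $V$ be a vector space with an $\FF_q$-structure, let $V^F$ act on $Z$, and let $X \in V^{*F}$. Then
\[
  \RG\bigl(Z \times^{V^F} V,\ X(Fv-v)\bigr) \cong \RG(Z)e_X[-2\dim V].
\]
\end{enumerate}
The isomorphisms in (a) and (c) are equivariant for finite groups acting on the data.
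\end{lemma}

\begin{proof}
Part (a) is given by the trace map. In (b), the Artin--Schreier sheaf $\mathcal L$ on $D$ attached to $\eta_1^q-\eta_2$ is the one attached to $\eta_1-\eta_2$, so it is nontrivial. The automorphism $(z,a) \mapsto (za,a)$ of $Z \times D$ shows that $H_c^i(Z,f) \otimes \mathcal L$ is a constant sheaf on $D$. Hence $H_c^i(Z,f)$ is killed by $\zeta-1$ for a primitive $p$th root of unity $\zeta$, and $\zeta-1$ is a unit in $\Lambda$.

In (c), substitute $t=X(v)+c$ with $c \in \FF_q$. The Artin--Schreier cover becomes the quotient of $Z \times V \times \FF_q$ by the relation $(zv_0,v,c) \sim (z,v_0+v,c-X(v_0))$ for $v_0 \in V^F$. Its cohomology is the complex of $V^F$-coinvariants of $\RG(Z) \otimes \Lambda[\FF_q][-2\dim V]$. On the summand that we want, the relation says that $v_0$ acts on $\RG(Z)$ by $\psi(X(v_0))$.
\end{proof}

We will apply (b) to the fibers of a morphism. By base change, the cohomology of the total space vanishes if that of every fiber does.

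\subsection{Deligne--Lusztig varieties}

\begin{definition}
For a parabolic subgroup $P=LU$, put
\[
  Y_P=\{g \in G : g^{-1}F(g) \in U\}, \qquad d_P=\dim U+\dim(U \cap FU).
\]
The group $G^F$ acts on $Y_P$ by left multiplication and $L^F$ acts by right multiplication.
\end{definition}

Fix $X \in \mfl_r^{*F}$ and let $S$ be its stabilizer in $L^F$. Then $\RG(Y_P)e_X$ is a complex of $(G^F,S)$-bimodules, and
\begin{equation}\label{eq:orbit}
  \RG(Y_P)e_X^L \cong \RG(Y_P)e_X \otimes_{\Lambda S}\Lambda L^F.
\end{equation}
Put $H=L_rU$ and define a homomorphism $\chi \colon H \to \bbA^1$ by $\chi(zu)=X(z)$. By Lang's theorem for $L_r$, multiplication identifies $Y_P \times^{L_r^F} L_r$ with $\{g : g^{-1}F(g) \in H\}$. Lemma \ref{lem:tools}(c) therefore gives an isomorphism of complexes of $(G^F,S)$-bimodules
\begin{equation}\label{eq:H model}
  \RG(Y_P)e_X[-2\dim \mfl_r] \cong \RG\bigl(\{g \in G : g^{-1}F(g) \in H\},\ \chi(g^{-1}F(g))\bigr).
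\end{equation}
Here and below, isomorphisms of complexes are taken in the derived category.

\subsection{Regular linear forms}

\begin{definition}[regularity]\label{def:regular}
Let $X \in \mfl_r^*$ and $\beta \in \Psi$. We say that $X$ is \emph{$\beta$-regular} if the pairing
\[
  \mfg_{\beta,s} \times \mfg_{-\beta,r-s} \to k, \qquad (Z,v) \mapsto X([Z,v]),
\]
is perfect for every $s \in [0,r]$. We say that $X$ is \emph{regular} if it is $\beta$-regular for every $\beta \in \Psi$.
\end{definition}

These conditions are invariant under $\bar L$. If $X$ is rational, the set of $\beta$ for which $X$ is $\beta$-regular is stable under $F$ and under $\beta \mapsto -\beta$. Note that $X([\mfg_{\beta,s},\mfg_{\gamma,r-s}])=0$ unless $\gamma=-\beta$.

Suppose, for example, that $r$ is an integer and that $X$ vanishes on the root spaces of $\bL$. Then $X$ is regular if and only if $X(\varpi^r d\alpha^\vee(1)) \neq 0$ for every root $\alpha$ outside $\bL$. This is Yu's condition GE1 \cite[Section 8]{Yu01}, and for a torus it is the regularity condition of \cite{Lus04}.

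\section{Change of parabolic subgroup}

In this section $X \in \mfl_r^{*F}$ need not be regular. For a parabolic subgroup $P_i=LU_i$, we write $H_i$ and $\chi_i$ for the associated group and homomorphism.

\subsection{A vanishing lemma}

Let $P_1,P_2,P_3$ be parabolic subgroups, and put
\[
  U_2^\circ=(U_1 \cap U_2)(U_2 \cap U_3), \qquad W=U_1^- \cap U_2 \cap U_3^-.
\]
The set $U_2^\circ$ is stable under conjugation by $L$. It is closed in $U_2$, since it is an orbit of a unipotent group on an affine variety.

\begin{lemma}\label{lem:triple}
Assume that $X$ is $\beta$-regular for every weight $\beta$ of $W$. For $y \in G$, put
\[
  T_y=\{(a,u,b) \in H_1 \times (U_2 \smallsetminus U_2^\circ) \times H_3 : aub=y\}.
\]
Then $\RG(T_y,\ \chi_1(a)+\chi_3(b))=0$.
\end{lemma}

\begin{proof}
Every $u \in U_2 \smallsetminus U_2^\circ$ can be written as $u_1zu_3$ with $u_1 \in U_1 \cap U_2$, $u_3 \in U_2 \cap U_3$ and $1 \neq z \in W$. We divide $T_y$ into a closed part and an open part, according to whether the image $\bar u \in \bar G$ lies in the image of $U_2^\circ$.

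On the closed part, we consider the fiber over a point $u$. We may choose $z \in W_{0+}$. After absorbing $u_1$ into $a$ and $u_3$ into $b$, which does not change the function, the fiber becomes $\{(a,b) : azb=y\}$. Let $s \in (0,r]$ be such that $z \in G_s \smallsetminus G_{s+}$, and let $Z \in \mfw_s$ be the image of $z$. Use the grading given by a cocharacter that defines $P_1$. Let $Z_{-m}$ be the nonzero component of $Z$ of lowest weight, so that $m>0$. Let $D$ be the product of the root subgroups of $(U_1 \cap U_3)_{r-s}$ of weight at least $m$. Taking the component of weight $m$ of the leading term defines a homomorphism $v \mapsto v_m$, with connected kernel, from $D$ onto the weight $m$ part of $(\mfu_1 \cap \mfu_3)_{r-s}$.

For $v \in D$, the commutator $zvz^{-1}v^{-1}$ lies in $\mfg_r$. It is the bracket of $Z$ with the leading term of $v$ if $s<r$, and it is $Z-\Ad(\bar v)Z$ if $s=r$. In both cases it has no component of negative weight, and its component of weight zero is $[Z_{-m},v_m]$. Therefore
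\[
  zvz^{-1} \in H_1, \qquad \chi_1(zvz^{-1})=X([Z_{-m},v_m]).
\]
The group $D$ acts on the fiber by $(a,b) \mapsto (azvz^{-1},v^{-1}b)$, and this adds $X([Z_{-m},v_m])$ to the function. By the regularity assumption this is a nonzero linear form in $v_m$. Lemma \ref{lem:tools}(b) shows that the fiber has no cohomology.

On the open part we have $\bar z \neq 1$, and the condition on $u$ depends only on the coset $uU_{2,r}$. The fiber over this coset is isomorphic to
\[
  \{(a,n,b) \in H_1 \times \mfu_{2,r} \times H_3 : anzb=y\}.
\]
Now use the grading given by a cocharacter that defines $P_2$. Let $m>0$ be the lowest weight occurring in $\bar z$, and let $Z_m \in \mfw_0$ be the corresponding component. Let $D$ be the weight $-m$ part of $(\mfu_1 \cap \mfu_2^- \cap \mfu_3)_r$. For $v \in D$ we have
\[
  zvz^{-1}=v+[Z_m,v]+n(v), \qquad [Z_m,v] \in \mfl_r, \quad n(v) \in \mfu_{2,r},
\]
where $n(v)$ is linear in $v$. Hence $D$ acts on the fiber by
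\[
  (a,n,b) \mapsto \bigl(a \cdot (v+[Z_m,v]),\ n+n(v),\ v^{-1}b\bigr).
\]
This adds the nonzero linear form $X([Z_m,v])$ to the function, and Lemma \ref{lem:tools}(b) applies again.
\end{proof}

\subsection{Pairs of parabolic subgroups}

For parabolic subgroups $P_2$ and $P_3$, put
\[
  Y_{P_2,P_3}=\{(g,u_2,u_3) \in G \times U_2 \times U_3 : g^{-1}F(g)=u_2u_3\}.
\]
The group $G^F$ acts by left multiplication on $g$, and $l \in L^F$ acts by $(gl,l^{-1}u_2l,l^{-1}u_3l)$.

\begin{proposition}\label{prop:pair}
Put $P_1=F^{-1}P_3$, and assume that $X$ is $\beta$-regular for every weight $\beta$ of $U_1^- \cap U_2 \cap U_3^-$. Then there is an isomorphism of complexes of $(G^F,S)$-bimodules
\[
  \RG(Y_{P_2,P_3})e_X \cong \RG(Y_{P_3})e_X[-2\dim U_2^\circ].
\]
\end{proposition}

\begin{proof}
Let $Y^\circ \subset Y_{P_2,P_3}$ be the closed subvariety on which $u_2 \in U_2^\circ$, and let $Y'$ be its complement. We first show that $\RG(Y')e_X=0$. The map $(g,u_2,u_3,z) \mapsto (gz,z^{-1}u_2z,z^{-1}u_3F(z))$ identifies $Y' \times^{L_r^F} L_r$ with
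\[
  Z=\{(g,u_2,b) \in G \times (U_2 \smallsetminus U_2^\circ) \times H_3 : g^{-1}F(g)=u_2b\}.
\]
By parts (a) and (c) of Lemma \ref{lem:tools}, it is enough to show that $\RG(H_1 \times Z,\chi_3(b))=0$. Since $F(H_1)=H_3$, the substitution $g'=ga^{-1}$, $b'=bF(a)^{-1}$, for $a \in H_1$, identifies $H_1 \times Z$ with
\[
  \{(g',a,u_2,b') \in G \times H_1 \times (U_2 \smallsetminus U_2^\circ) \times H_3 : g'^{-1}F(g')=au_2b'\}.
\]
We have $\chi_3(b)=\chi_1(a)^q+\chi_3(b')$, and we may replace this function by $\chi_1(a)+\chi_3(b')$. The fibers of the projection to $g'$ are the varieties $T_y$, so Lemma \ref{lem:triple} gives the vanishing.

It remains to compute the cohomology of $Y^\circ$. Consider the equivariant map
\begin{align*}
  Y_{P_3} \times (U_1 \cap U_2) \times (U_2 \cap U_3) &\to Y^\circ, \\
  (g,a,b) &\mapsto \bigl(ga^{-1},\ ab,\ b^{-1}g^{-1}F(g)F(a)^{-1}\bigr).
\end{align*}
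It is the pullback of the multiplication map $(U_1 \cap U_2) \times (U_2 \cap U_3) \to U_2^\circ$, which is a torsor under $U_1 \cap U_2 \cap U_3$. Applying Lemma \ref{lem:tools}(a) to this map and to the projection to $Y_{P_3}$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:change}
Let $P=LU$ and $P'=LU'$ be parabolic subgroups, and assume that $X$ is $\beta$-regular for every weight $\beta$ of $U \cap U'^-$. Then there is an isomorphism of complexes of $(G^F,L^F)$-bimodules
\[
  \RG(Y_P)e_X^L[d_P] \cong \RG(Y_{P'})e_X^L[d_{P'}].
\]
\end{theorem}

\begin{proof}
The map $(g,u_2,u_3) \mapsto (gu_2,u_3,F(u_2))$ is an equivariant isomorphism $Y_{F^{-1}P',P} \to Y_{P,P'}$. Proposition \ref{prop:pair} applies to both sides. Indeed, the weights at which it requires regularity belong to $F^{-1}(U^- \cap U')$ for the first variety and to $U \cap U'^-$ for the second. Together with \eqref{eq:orbit}, this gives
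\[
  \RG(Y_P)e_X^L[-2c] \cong \RG(Y_{P'})e_X^L[-2c'],
\]
where $c$ and $c'$ are the two values of $\dim U_2^\circ$. We must check that $d_P+2c=d_{P'}+2c'$.

Put $m_\beta=\sum_{0 \leq s \leq r}\dim \mfg_{\beta,s}$. Let $x,y \colon \Psi \to \{0,1\}$ be the characteristic functions of the weights of $U$ and $U'$, and write $x^+(\beta)=x(F\beta)$ and $y^+(\beta)=y(F\beta)$. Summing over $\beta \in \Psi$, we have
\begin{align*}
  d_P&=\textstyle\sum m_\beta\,(x+xx^+), & c&=\textstyle\sum m_\beta\, y^+(x+x^+-xx^+), \\
  d_{P'}&=\textstyle\sum m_\beta\,(y+yy^+), & c'&=\textstyle\sum m_\beta\, x(y+y^+-yy^+).
\end{align*}
Since $m_{F\beta}=m_\beta$, we have $\sum m_\beta x^+y^+=\sum m_\beta xy$. Hence
\[
  d_P+2c-d_{P'}-2c'=\textstyle\sum m_\beta\, t(\beta), \qquad t=x-y+xx^+(1-2y^+)-yy^+(1-2x).
\]
If $X$ is not $\beta$-regular, then $x=y$ and $x^+=y^+$ at $\beta$, so $t(\beta)=0$. If $X$ is $\beta$-regular, then $m_\beta=m_{-\beta}$. Replacing $\beta$ by $-\beta$ replaces each characteristic function by one minus itself, and expanding gives
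\[
  t(\beta)+t(-\beta)=h(F\beta)-h(\beta), \qquad h=x+y-2xy.
\]
These terms cancel along each $F$-orbit.
\end{proof}

\section{Lusztig induction is a Morita equivalence}

In this section $X \in \mfl_r^{*F}$ is regular, and we fix a parabolic subgroup $P=LU$.

\subsection{Removing a pair of layers}

For $t>r/2$ the group $G_t$ is commutative, and so is $G_{(r/2)+}$. For these indices, $N_t=U_t^-U_t$ is an $F$-stable subgroup that is normalized by $L$ and does not depend on $P$. For $0 \leq s \leq r/2$, the group $N_{(r-s)+}$ commutes with $G_s$. We may therefore define
\[
  G^{[s]}=LG_s/N_{(r-s)+}, \qquad U^{[s]}=U_s/U_{(r-s)+}, \qquad Y^{[s]}=\{g \in G^{[s]} : g^{-1}F(g) \in U^{[s]}\}.
\]
The group $G^{[s]}$ is connected and contains $L$. Put
\[
  d^{[s]}=\dim U^{[s]}+\dim(U^{[s]} \cap FU^{[s]}), \qquad C^{[s]}=\RG(Y^{[s]})e_X.
\]
Thus $Y^{[0]}=Y_P$ and $d^{[0]}=d_P$. The isomorphism \eqref{eq:H model} holds for $Y^{[s]}$, with the same proof.

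Choose a subdivision of $[0,r/2]$ that contains every $t$ in this interval with $\mfg_t \neq 0$ or $\mfg_{r-t} \neq 0$. Fix two consecutive points $s<s'$ of the subdivision. Write $\Gamma=G^{[s]}$, and let $\Gamma^+ \subset \Gamma$ be the image of $LG_{s+}$. The image of $L_rN_{r-s}$ is a normal vector subgroup
\[
  V=\mfl_r \oplus \mfn_{r-s} \subset \Gamma,
\]
and $G^{[s']}=\Gamma^+/\mfn_{r-s}$. If $s=0$, then $\Gamma$ acts on $V=\mfg_r$ through $\bar G$. If $s>0$, an element of $G_s$ with image $Z \in \mfg_s$ fixes $\mfl_r$ and adds to $v \in \mfn_{r-s}$ the component of $[Z,v]$ in $\mfl_r$. Extend $X$ to $V$ by zero, and put
\[
  \Xi_P=\{\xi \in V^* : \xi|_{\mfl_r}=X,\ \xi|_{\mfu_{r-s}}=0\}.
\]
The group $U_s$ acts on $\Xi_P$ through $U_s/U_{s+}$.

\begin{lemma}\label{lem:orbit}
For any parabolic subgroup $P'=LU'$, the map $a \mapsto aX$ is an isomorphism from $(U \cap U')_s/(U \cap U')_{s+}$ to $\Xi_P \cap \Xi_{P'}$. In particular, $U_s/U_{s+}$ acts simply transitively on $\Xi_P$.
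\end{lemma}

\begin{proof}
The intersection is $X+(\mfu^- \cap \mfu'^-)_{r-s}^*$, and it is stable under $(U \cap U')_s$. Use the grading given by a cocharacter that defines $P$. Suppose that $a$ involves only weights $\geq m$, and let $Z$ be its component of weight $m$. For $\xi \in \Xi_P$, the form $a\xi-\xi$ vanishes in weights $>-m$ and equals $-X([Z,\cdot])$ in weight $-m$. By regularity, the orbit map is an isomorphism on each graded piece. The lemma follows by induction on $m$.
\end{proof}

\begin{proposition}\label{prop:layer}
There is an isomorphism of complexes of $(\Gamma^F,S)$-bimodules
\[
  C^{[s]}[d^{[s]}] \cong \Lambda\Gamma^F \otimes_{\Lambda\Gamma^{+F}} C^{[s']}[d^{[s']}].
\]
\end{proposition}

\begin{proof}
Put
\[
  \delta=\dim \mfl_r, \qquad \mu=\dim \mfu_s=\dim \mfu^-_{r-s}, \qquad \nu=\dim \mfu_{r-s}=\dim \mfu_s^-,
\]
and let $\mu'$ and $\nu'$ be the dimensions of $(\mfu \cap F\mfu)_s$ and $(\mfu \cap F\mfu)_{r-s}$. Consider
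\[
  \widetilde Y=\{(g,\xi) \in \Gamma \times \Xi_P : g^{-1}F(g) \in U^{[s]}V\}.
\]
Write $g^{-1}F(g)=un$ with $u \in U^{[s]}$ and $n \in V$, and put $f(g,\xi)=\xi(n)$. This is well defined because $\xi$ vanishes on $U^{[s]} \cap V=\mfu_{r-s}$. The function $f$ is invariant under the left action of $\Gamma^F$ and under the action $(g,\xi) \mapsto (gl,l^{-1}\xi)$ of $S$. We compute $\RG(\widetilde Y,f)$ in two ways.

First project to $g$. By Lemma \ref{lem:tools}(b), a fiber has no cohomology unless $n \in \mfl_r \oplus \mfu_{r-s}$. On this closed locus $f=X(n)$ does not depend on $\xi$. Hence \eqref{eq:H model} gives
\begin{equation}\label{eq:first}
  \RG(\widetilde Y,f) \cong C^{[s]}[-2\delta-2\mu].
\end{equation}

Next project to $\Gamma/V \times \Xi_P$. Replacing $g$ by $gv$, with $v \in V$, replaces $n$ by $n+Fv-u^{-1}vu$. This adds
\[
  (F^{-1}\xi)(v)^q-(u\xi)(v)
\]
to $f$. By Lemma \ref{lem:tools}(b), we may replace $\widetilde Y$ by the closed subvariety $\widetilde Y_0$ defined by $F^{-1}\xi=u\xi$. On $\widetilde Y_0$, the form $F^{-1}\xi$ lies in $\Xi_P \cap \Xi_{F^{-1}P}$.

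The group $A=U^{[s]} \cap F^{-1}U^{[s]}$ acts on $\widetilde Y_0$ by $(g,\xi)a=(ga,F(a)^{-1}\xi)$, and this action preserves $f$. By Lemma \ref{lem:orbit}, $A$ acts transitively on $\Xi_P \cap \Xi_{F^{-1}P}$. The stabilizer $A^+$ of $X$ is connected and has codimension $\mu'$. Hence $\widetilde Y_0=\widetilde Y_1 \times^{A^+} A$, where $\widetilde Y_1 \subset \widetilde Y_0$ is the locus $\xi=X$. Lemma \ref{lem:tools}(a), applied to the two maps out of $\widetilde Y_1 \times A$, gives
\[
  \RG(\widetilde Y_0,f) \cong \RG(\widetilde Y_1,f)[-2\mu'].
\]
The condition $uX=X$ that defines $\widetilde Y_1$ says that $u$ lies in the image $U^+$ of $U_{s+}$, again by Lemma \ref{lem:orbit}. By Lang's theorem for $\Gamma^+$,
\[
  \widetilde Y_1=\Gamma^F \times^{\Gamma^{+F}} \{g \in \Gamma^+ : g^{-1}F(g) \in U^+V\}.
\]
The second factor is a torsor under $\mfn_{r-s}$ over the variety that appears in \eqref{eq:H model} for $G^{[s']}$, and $f$ is the pullback of the function that appears there. Since $\dim \mfn_{r-s}=\mu+\nu$, we obtain
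\begin{equation}\label{eq:second}
  \RG(\widetilde Y,f) \cong \Lambda\Gamma^F \otimes_{\Lambda\Gamma^{+F}} C^{[s']}[-2\delta-2\mu-2\nu-2\mu'].
\end{equation}

It remains to compare the shifts in \eqref{eq:first} and \eqref{eq:second}. By regularity, $\nu'=\dim(\mfu^- \cap F\mfu^-)_s$. Hence both $\mu-\mu'$ and $\nu-\nu'$ equal $\dim(\mfu^- \cap F\mfu)_s$, and
\[
  d^{[s]}-d^{[s']}=\mu+\nu+\mu'+\nu'=2\nu+2\mu'. \qedhere
\]
\end{proof}

\subsection{The Heisenberg group}

Put
\[
  J=U^-_{r/2}L_rU_{r/2}, \qquad \cH=J/N_{(r/2)+}.
\]
Since $J$ contains $G_r \supset [G_{r/2},G_{r/2}]$, it is a subgroup of $G$. It is connected, $F$-stable and normalized by $L$. We have $LG_{r/2}=LJ$ and $L \cap J=L_r$. The group $\cH$ is a central extension of $\mfn_{r/2}$ by $\mfl_r$. In this subsection we write $\mfu$ for its commutative subgroup $U^{[r/2]} \cong \mfu_{r/2}$, and we put $d=d^{[r/2]}$.

By regularity, $X([\cdot,\cdot])$ is a symplectic form on $\mfn_{r/2}$, and $\mfu$ is a Lagrangian subspace. The Stone--von Neumann theorem gives
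\[
  \Lambda\cH^Fe_X \cong \End_\Lambda(\rho_X),
\]
where $\rho_X$ is a free $\Lambda$-module of rank $q^{\dim \mfu}$. The same holds for $-X$, and $\rho_{-X}$ is dual to $\rho_X$. Let
\[
  Y_\cH=\{h \in \cH : h^{-1}F(h) \in \mfu\}.
\]
The group $\cH^F$ acts on $Y_\cH$ by left multiplication, and $S$ acts by conjugation.

\begin{proposition}\label{prop:heisenberg}
The complex $\RG(Y_\cH)e_X$ is concentrated in degree $d$. The representation $\omega_X=H_c^d(Y_\cH)e_X$ of $S \ltimes \cH^F$ restricts to $\rho_X$ on $\cH^F$.
\end{proposition}

\begin{proof}
As complexes of $\cH^F$-modules, $\RG(Y_\cH)e_{\pm X} \cong \rho_{\pm X} \otimes E_\pm$ for perfect complexes $E_\pm$ of $\Lambda$-modules. The map $(h,h') \mapsto (h^{-1}h',h^{-1}F(h),h'^{-1}F(h'))$ identifies the quotient of $Y_\cH \times Y_\cH$ by the diagonal action of $\cH^F$ with
\[
  \Sigma=\{(x,u,u') \in \cH \times \mfu \times \mfu : F(x)=u^{-1}xu'\}.
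\]
Thus $E_- \otimes^{\mathbf L} E_+ \cong \RG(\Sigma)e_X$, where $\mfl_r^F$ acts by translation on $x$.

Let $\bar x$ be the image of $x$ in $\mfn_{r/2}$. By Lemma \ref{lem:tools}(c), the contribution of the open set $\bar x \notin \mfu$ is a shift of
\[
  \RG\bigl(\{(x,u,u',z) \in \cH \times \mfu \times \mfu \times \mfl_r : \bar x \notin \mfu,\ F(x)=u^{-1}xu'z\},\ X(z)\bigr).
\]
For fixed $x$, an element $v \in \mfu$ acts on this variety by multiplying both $u$ and $u'$ by $v$ and correcting $z$ by the commutator of $x$ and $v$. This adds $\pm X([\bar x,v])$ to the function. Since $\mfu$ is Lagrangian, this linear form in $v$ is nonzero. So the contribution vanishes.

If $\bar x \in \mfu$, write $x=x_0z$ with $x_0 \in \mfu$ and $z \in \mfl_r$. The equation of $\Sigma$ then says that $x_0 \in A=\mfu \cap F^{-1}\mfu$, that $F(z)=z$, and that $u'=ux_0^{-1}F(x_0)$. This locus is therefore $\mfl_r^F \times A \times \mfu$. We conclude that
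\[
  E_- \otimes^{\mathbf L} E_+ \cong \Lambda[-2d].
\]
Since $\Lambda$ is local, it follows that $E_\pm \cong \Lambda[-i_\pm]$ with $i_-+i_+=2d$.

The group $A$ acts freely on $Y_\cH$ by right multiplication. The quotient $Y_\cH/A$ is closed in $\cH/A$, so it is affine. It is cohomologically smooth of dimension $\dim \mfu-\dim A$, because $Y_\cH$ is \'etale over $\mfu$. By Artin's vanishing theorem and Poincar\'e duality, it has no compactly supported cohomology below this degree. Hence $H_c^i(Y_\cH)=0$ for $i<\dim \mfu+\dim A=d$. So $i_\pm \geq d$, and therefore $i_\pm=d$.
\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{thm:morita}
Let $X \in \mfl_r^{*F}$ be regular.
\begin{enumerate}[label=(\alph*)]
\item $H_c^i(Y_P)e_X^L=0$ for $i \neq d_P$.
\item The bimodule $\cM_X=H_c^{d_P}(Y_P)e_X^L$ is projective over $\Lambda G^F$ and over $\Lambda L^F$, and its isomorphism class does not depend on $P$. For a $\Lambda L^Fe_X^L$-module $\tau$, we have
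\begin{equation}\label{eq:formula}
  \cM_X \otimes_{\Lambda L^F}\tau \cong \Ind_{SJ^F}^{G^F}(\omega_X \otimes e_X\tau).
\end{equation}
This functor multiplies $\Lambda$-ranks by $[\bar G^F:\bar L^F]\,q^{\dim(U_{0+}/U_r)}$.
\item $\cM_X$ induces a Morita equivalence between $\Lambda L^Fe_X^L$ and $\Lambda G^Fe_X^G$ if and only if the stabilizer of $X$ in $\bar G^F$ is contained in $\bar L^F$.
\end{enumerate}
\end{theorem}

In \eqref{eq:formula}, the group $S \ltimes J^F$ acts on $\omega_X$ through $S \ltimes \cH^F$ and on $e_X\tau$ through $S$. Both copies of $\mfl_r^F$ act on the tensor product by $\psi \circ X$, so the action factors through $SJ^F$.

\begin{proof}
By Lang's theorem, $Y^{[r/2]}=(G^{[r/2]})^F \times^{\cH^F} Y_\cH$, and $l \in S$ acts by $(\gamma,h) \mapsto (\gamma l,l^{-1}hl)$. Applying Proposition \ref{prop:layer} along the subdivision, and then Proposition \ref{prop:heisenberg}, we find
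\begin{equation}\label{eq:bimodule}
  \RG(Y_P)e_X[d_P] \cong \Lambda G^F \otimes_{\Lambda J^F}\omega_X, \qquad (g \otimes w)\,l=gl \otimes l^{-1}w \quad (l \in S).
\end{equation}
Together with \eqref{eq:orbit}, this proves (a) and \eqref{eq:formula}.

The module in \eqref{eq:bimodule} is projective over $\Lambda G^F$ because $J^F$ is a $p$-group. It is projective over $\Lambda S$ because $S$ acts on $G^F/J^F$ with all stabilizers equal to the $p$-group $\mfl_r^F$. Independence of $P$ is Theorem \ref{thm:change}. The functor multiplies ranks by $[G^F:L^FJ^F]\,q^{\dim \mfu_{r/2}}$. This is the number stated in (b), since $\dim \mfn_t=\dim \mfu_t+\dim \mfu_{r-t}$ by regularity.

We turn to (c). We use the following form of Clifford's theorem. Let $N$ be a normal abelian $p$-subgroup of a finite group, and let $\eta$ be a character of $N$. Induction from a subgroup containing the stabilizer of $\eta$ is an equivalence between the categories of $\Lambda$-representations of the two groups that lie over the respective orbits of $\eta$.

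For $0<s \leq r/2$, let $\cR_s$ be the category of $\Lambda(G^{[s]})^Fe_X^L$-modules. We claim that $\tau \mapsto \Ind_{SJ^F}^{L^FJ^F}(\omega_X \otimes e_X\tau)$ is an equivalence from $\Lambda L^Fe_X^L$-modules to $\cR_{r/2}$. Indeed, the functor $\tau \mapsto e_X\tau$ and the induction are equivalences by Clifford's theorem. Tensoring with $\omega_X$ has inverse $\operatorname{Hom}_{\cH^F}(\omega_X,-)$, because $\Lambda\cH^Fe_X=\End_\Lambda(\omega_X)$.

Now let $s<s'$ be consecutive points of the subdivision, with $\Gamma$, $\Gamma^+$ and $V$ as before. Then $\cR_{s'}$ is the category of $\Lambda\Gamma^{+F}$-modules that lie over the $\Gamma^{+F}$-orbit of the character $\psi \circ X$ of $V^F$. Suppose that $s>0$. By regularity, $\mfn_s^F$ acts simply transitively on the set of rational linear forms on $V$ that restrict to $X$ on $\mfl_r$. Hence the stabilizer of $\psi \circ X$ in $\Gamma^F$ lies in $\Gamma^{+F}$, and the modules lying over its $\Gamma^F$-orbit are exactly the objects of $\cR_s$. So induction is an equivalence $\cR_{s'} \to \cR_s$.

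It follows that the functor \eqref{eq:formula} takes values in $\Lambda G^Fe_X^G$-modules, and that it is an equivalence if and only if the last induction, for $s=0$, is one. Here $\Gamma^{+F}$ is the preimage of $\bar L^F$ in $G^F$. If it contains the stabilizer of $X$, Clifford's theorem applies. Otherwise, choose $g \notin \Gamma^{+F}$ that fixes $X$, and let $\sigma=\Ind_{V^F}^{\Gamma^{+F}}(\psi \circ X)$. The double coset of $g$ contributes a nonzero term to the Mackey formula for $\End(\Ind_{\Gamma^{+F}}^{G^F}\sigma)$. So induction is not full.
\end{proof}

\begin{remark}
The condition in (c) does not follow from regularity. For $\SL_2$ with $p=2$, $\x$ hyperspecial and $\bL$ a torus, every nonzero $X$ is regular and is fixed by the Weyl group. Parts (a) and (b) still apply in such cases. In particular, they show that for every character of a torus that is regular in the sense of \cite{Lus04}, and for every Borel subgroup, the corresponding cohomology lies in one degree.
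\end{remark}

\section{Jordan decomposition}

\subsection{Compatibility with Lusztig induction}

Let $e_{\reg} \in \Lambda\mfl_r^F$ be the sum of the $e_X$ over all regular $X \in \mfl_r^{*F}$, and put
\[
  \cM_L^G=H_c^{d_P}(Y_P)e_{\reg}.
\]
This is the direct sum of the bimodules $\cM_X$ over the regular orbits, so it does not depend on $P$.

\begin{lemma}\label{lem:support}
Let $X \in \mfl_r^{*F}$ and $\xi \in \mfg_r^{*F}$ be arbitrary. If $e_\xi\RG(Y_P)e_X \neq 0$, then some $\bar G$-conjugate of $\xi$ agrees with $X$ on $\mfl_r \oplus \mfu_r$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:tools}(c) to the action of $\mfg_r^F \times \mfl_r^F$ on $Y_P$. Up to a shift, the complex in question is
\[
  \RG\bigl(\{(n,g,b) \in \mfg_r \times G \times H : g^{-1}nF(g)=b\},\ \chi(b)-\xi(n)\bigr).
\]
For fixed $g$, an element $v \in \mfl_r \oplus \mfu_r$ acts by $(n,b) \mapsto (n+gvg^{-1},vb)$. This adds $(X-g^{-1}\xi)(v)$ to the function, so the assertion follows from Lemma \ref{lem:tools}(b).
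\end{proof}

Now let $\bM \subset \bL$ be a second twisted Levi subgroup of $\bG$ whose building contains $\x$. All of our definitions apply to the pairs $\bM \subset \bG$ and $\bM \subset \bL$. We write $Y^L$ for Deligne--Lusztig varieties formed in $L$.

\begin{theorem}\label{thm:compatibility}
Let $X \in \mfm_r^{*F}$ be $\beta$-regular for every weight $\beta$ of the central torus of $\bM$ on $\Lie \bG/\Lie \bL$. For every parabolic subgroup $Q \subset G$ with Levi factor $M$, there is an isomorphism of complexes of $(G^F,M^F)$-bimodules
\[
  \RG(Y_Q)e_X^M[d_Q] \cong \cM_L^G \otimes_{\Lambda L^F}\RG(Y^L_{Q \cap L})e_X^M[d_{Q \cap L}].
\]
\end{theorem}

\begin{proof}
Choose $P=LU$ and put $Q'=(Q \cap L)U$. The parabolic subgroups $Q$ and $Q'$ differ only in weights outside $\bL$. By Theorem \ref{thm:change}, we may assume that $Q=Q'$. Then $d_Q=d_P+d_{Q \cap L}$. By Lang's theorem for $L$, multiplication is an isomorphism $Y_P \times^{L^F} Y^L_{Q \cap L} \to Y_Q$. Since $L^F$ acts freely, the K\"unneth formula gives
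\[
  \RG(Y_Q)e_X^M \cong \RG(Y_P) \otimes^{\mathbf L}_{\Lambda L^F}\RG(Y^L_{Q \cap L})e_X^M.
\]

We claim that $e_{\reg}$ acts as the identity on the second factor. By Lemma \ref{lem:support} for $\bM \subset \bL$, it is enough to show that a form $\xi \in \mfl_r^*$ is regular if it agrees with $X$ on $(Q \cap L)_r$. Use the grading given by a cocharacter that defines $Q$. The pairings of Definition \ref{def:regular} for $\xi$ are then block triangular, and their diagonal blocks are the pairings defined by $X$. These are perfect by assumption, which proves the claim.

We may therefore replace the first factor by $\RG(Y_P)e_{\reg}$. By Theorem \ref{thm:morita}, this is $\cM_L^G[-d_P]$, and $\cM_L^G$ is projective over $\Lambda L^F$.
\end{proof}

\subsection{Reductive groups over $\cO/\varpi^{r+1}$}\label{subsec:jordan}

Assume now that $\bG$ is a reductive group scheme over $\cO$, that $\x$ is the corresponding hyperspecial point, and that $r \geq 1$ is an integer. Then $G^F=\bG(\cO_r)$, where $\cO_r=\cO/\varpi^{r+1}$. We use $\varpi$ to identify $\mfg_s$ with $\mfg=\Lie \bar G$ for each integer $s$. We make the following standard hypotheses:
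\begin{enumerate}[label=\textbullet]
\item $p$ is good for $\bar G$ and does not divide the order of $\pi_1(\bar G_{\der})$;
\item $\mfg$ has a nondegenerate $\bar G$-invariant symmetric bilinear form defined over $\FF_q$.
\end{enumerate}
The form identifies $\mfg^*$ with $\mfg$, so every $\xi \in \mfg^{*F}$ has a Jordan decomposition. For a semisimple $X_0 \in \mfg^{*F}$, let $b_{X_0}^G$ be the sum of the $e_\xi$ over all $\xi \in \mfg^{*F}$ whose semisimple part is $\bar G^F$-conjugate to $X_0$. As $X_0$ runs over representatives of the semisimple classes, these are orthogonal central idempotents of $\Lambda G^F$ with sum $1$.

The centralizer $\bar L$ of $X_0$ is connected because $p$ is not a torsion prime \cite[Theorem 3.14]{Ste75}, and it is a Levi subgroup because $p$ is good. Lift an $F$-stable maximal torus of $\bar L$ to a maximal torus of $\bG$ over $\cO$. The roots of $\bar L$ then define a twisted Levi subgroup $\bL \subset \bG$ over $\cO$ that lifts $\bar L$.

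The form $X_0$ vanishes on the root spaces and coroots of $\bar L$. These span $\Lie \bar L_{\der}$, since $p$ does not divide the order of $\pi_1(\bar L_{\der})$. So $\psi \circ X_0$ comes from a character of the last congruence subgroup of the abelian group $(\bL/\bL_{\der})(\cO_r)$. Extend it to a character of this abelian group, enlarging $\Lambda$ if necessary, and let $\phi \colon L^F \to \Lambda^\times$ be the pullback.

\begin{theorem}\label{thm:jordan}
The functor $\cJ(\tau)=\cM_L^G \otimes_{\Lambda L^F}(\phi \otimes \tau)$ is an equivalence
\[
  \Lambda \bL(\cO_r)b_0^L\text{-}\mathrm{mod} \xrightarrow{\ \sim\ } \Lambda \bG(\cO_r)b_{X_0}^G\text{-}\mathrm{mod}.
\]
It induces a bijection of blocks that preserves decomposition matrices, and it multiplies character degrees by $[\bar G^F:\bar L^F]\,q^{(r-1)\dim \bar U}$.
\end{theorem}

\begin{proof}
Let $\Omega$ be the set of elements $X_0+X_1$ with $X_1 \in \mfl^{*F}$ nilpotent. Twisting by $\phi$ identifies modules over $\Lambda L^Fb_0^L$ with modules over $\Lambda L^F\sum_{X \in \Omega}e_X$.

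Let $X \in \Omega$, viewed as an element of $\mfl$. Its adjoint action on $\mfn$ is invertible because that of $X_0$ is, so $X$ is regular. By uniqueness of the Jordan decomposition, an element of $\bar G^F$ that carries $X$ into $\Omega$ fixes $X_0$, and so lies in $\bar L^F$. Hence the condition of Theorem \ref{thm:morita}(c) holds. It also follows that the $\bar L^F$-orbits in $\Omega$ correspond bijectively to the $\bar G^F$-orbits that make up $b_{X_0}^G$. The theorem follows by applying Theorem \ref{thm:morita} to each orbit.
\end{proof}

Finally, let $\bT \subset \bG$ be a maximal torus over $\cO$, and let $\theta \colon \bT(\cO_r) \to \overline\QQ_\ell^\times$ be any character. Its restriction to the last congruence subgroup is $\psi \circ X_0$ for a semisimple $X_0$, and we may choose $\bL \supset \bT$. The character $\theta_0=\theta\phi^{-1}$ is trivial on the last congruence subgroup. We use a subscript $\theta$ for the functor $- \otimes_{T^F}\theta$.

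\begin{corollary}\label{cor:torus}
For every Borel subgroup $B \supset T$ and every integer $i$,
\[
  H_c^{d_B+i}(Y_B,\overline\QQ_\ell)_\theta \cong \cJ\bigl(H_c^{d_{B \cap L}+i}(Y^L_{B \cap L},\overline\QQ_\ell)_{\theta_0}\bigr).
\]
\end{corollary}

\begin{proof}
By the definition of $\bL$, Theorem \ref{thm:compatibility} applies with $\bM=\bT$ and $X=X_0$. It identifies the left side with $\cM_L^G \otimes_{\Lambda L^F}H_c^{d_{B \cap L}+i}(Y^L_{B \cap L},\overline\QQ_\ell)_\theta$. The quotient map $\bL \to \bL/\bL_{\der}$ sends $Y^L_{B \cap L}$ into the finite set $(\bL/\bL_{\der})(\cO_r)$. So $\phi$ extends to a locally constant function on $Y^L_{B \cap L}$ that transforms by $\phi$ under both $L^F$ and $T^F$. Multiplication by this function identifies the $\theta$-part of the cohomology with the twist by $\phi$ of the $\theta_0$-part.
\end{proof}

\begin{thebibliography}{BDR17}

\bibitem[BC24]{BC24}
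R.~Bezrukavnikov and C.~Chan, \emph{Generic character sheaves on parahoric subgroups}, arXiv preprint, 2024.

\bibitem[BDR17]{BDR17}
C.~Bonnaf\'e, J.-F.~Dat, and R.~Rouquier, \emph{Derived categories and Deligne--Lusztig varieties II}, Ann. of Math. (2) \textbf{185} (2017), 609--670.

\bibitem[BR03]{BR03}
C.~Bonnaf\'e and R.~Rouquier, \emph{Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{97} (2003), 1--59.

\bibitem[Bro90]{Bro90}
M.~Brou\'e, \emph{Isom\'etries de caract\`eres et \'equivalences de Morita ou d\'eriv\'ees}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{71} (1990), 45--63.

\bibitem[BW16]{BW16}
M.~Boyarchenko and J.~Weinstein, \emph{Maximal varieties and the local Langlands correspondence for $GL(n)$}, J. Amer. Math. Soc. \textbf{29} (2016), 177--236.

\bibitem[CI21]{CI21}
C.~Chan and A.~Ivanov, \emph{Cohomological representations of parahoric subgroups}, Represent. Theory \textbf{25} (2021), 1--26.

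\bibitem[CO21]{CO21}
C.~Chan and M.~Oi, \emph{Geometric $L$-packets of Howe-unramified toral supercuspidal representations}, arXiv preprint, 2021.

\bibitem[CS17]{CS17}
Z.~Chen and A.~Stasinski, \emph{The algebraisation of higher Deligne--Lusztig representations}, Selecta Math. (N.S.) \textbf{23} (2017), 2907--2926.

\bibitem[CS23]{CS23}
Z.~Chen and A.~Stasinski, \emph{The algebraisation of higher level Deligne--Lusztig representations II: odd levels}, arXiv preprint, 2023.

\bibitem[G\'er77]{Ger77}
P.~G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra \textbf{46} (1977), 54--101.

\bibitem[Hil93]{Hil93}
G.~Hill, \emph{A Jordan decomposition of representations for $GL_n(\mathcal O)$}, Comm. Algebra \textbf{21} (1993), 3529--3543.

\bibitem[IN25]{IN25}
A.~Ivanov and S.~Nie, \emph{Convex elements and cohomology of deep level Deligne--Lusztig varieties}, arXiv preprint, 2025.

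\bibitem[Lus84]{Lus84}
G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Stud., vol.~107, Princeton University Press, 1984.

\bibitem[Lus04]{Lus04}
G.~Lusztig, \emph{Representations of reductive groups over finite rings}, Represent. Theory \textbf{8} (2004), 1--14.

\bibitem[MP94]{MP94}
A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.

\bibitem[MP96]{MP96}
A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996), 98--121.

\bibitem[Nie24]{Nie24}
S.~Nie, \emph{Decomposition of higher Deligne--Lusztig representations}, arXiv preprint, 2024.

\bibitem[Sta09]{Sta09}
A.~Stasinski, \emph{Unramified representations of reductive groups over finite rings}, Represent. Theory \textbf{13} (2009), 636--656.

\bibitem[Ste75]{Ste75}
R.~Steinberg, \emph{Torsion in reductive groups}, Advances in Math. \textbf{15} (1975), 63--92.

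\bibitem[Yu01]{Yu01}
J.-K.~Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001), 579--622.

\bibitem[Zhu17]{Zhu17}
X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. (2) \textbf{185} (2017), 403--492.

\end{thebibliography}

\end{document}
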